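\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Cn}{\mathbb{C}^n}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\cont}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\zbar}{\overline{z}}
\newcommand{\rea}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Polynomially convex embeddings via Baire category]{Polynomially convex embeddings via Jensen measures and Baire category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gupta and Shafikov proved that a compact $2k$-dimensional submanifold of $\C^{3k-1}$, $k>1$, has small perturbations that are polynomially convex and totally real away from finitely many generic CR-singularities. We give a short proof. Its global step is a category argument that takes no notice of complex tangencies, and its local step is one explicit inequality. The global step works for $m$-manifolds in $\Cn$ whenever $m<n$. Consequently, every compact smooth $m$-manifold has a smooth polynomially convex embedding into $\C^{m+1}$.
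\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec_intro}

Polynomially convex sets are the compact sets to which the Oka--Weil approximation theorem applies, so it is natural to ask when a compact $m$-manifold in $\Cn$ can be perturbed into one (see Section~\ref{sec_back} for definitions). For closed manifolds this requires $m<n$. For totally real manifolds the condition $m<n$ is also sufficient, by work of Forstneri\v{c}--Rosay~\cite{FoRo93}, Forstneri\v{c}~\cite{Fo94} and L\o w--Wold~\cite{LoWo09}. When $n<\lfloor 3m/2\rfloor$, however, complex tangencies cannot always be removed. Gupta and Shafikov~\cite{GuSh20} treated the case in which they are generically isolated, and our purpose is to give a simpler proof of their theorem.

\begin{theorem}[Gupta--Shafikov]\label{thm_main}
Let $k>1$ and $s\geq 2$, and let $M\subset\C^{3k-1}$ be a smooth compact connected submanifold of dimension $2k$, with or without boundary. Then $M$ has arbitrarily $\cont^s$-small perturbations $M'$ that are polynomially convex and are totally real except at finitely many generic CR-singularities.
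\end{theorem}

As in \cite{GuSh20}, \emph{generic} means nondegenerate and real analytic. The original proof depends on two substantial results. One is Coffman's theorem on the convergence of the normal form at such a point~\cite{Co06}. The other is the relative perturbation theorem of Arosio--Wold for totally real manifolds~\cite{ArWo19}. The later extensions to other dimensions \cite{GuSh21,ArSaWo25,GuSh25} also rest on the Arosio--Wold theorem or on refinements of it. We use neither result. The first is replaced by an inequality that involves only the quadratic terms of $M$ (Lemma~\ref{lem_local}). The second is replaced by the following statement, which has no hypothesis on the tangent spaces.

\begin{theorem}\label{thm_baire}
Let $M$ be a smooth compact manifold of dimension $m<n$, with or without boundary. Let $F_0:M\to\Cn$ be a smooth embedding and $K\subset M$ a closed, possibly empty, set. Let $\E$ be the space of smooth embeddings $M\to\Cn$ that agree with $F_0$ on $K$, with the $\cont^\infty$-topology. Then all $F$ in a dense $G_\delta$ subset of $\E$ satisfy
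\[
\widehat{F(M)}=F(M)\cup\widehat{F_0(K)}.
\]
\end{theorem}

The proof takes about a page. A small perturbation puts any $n+1$ disjoint small pieces of $M$ into $n+1$ algebraic hypersurfaces with empty intersection, and then no Jensen measure can charge all of the pieces. By Baire's theorem, a generic $F$ has no Jensen measure with more than $n$ points of support outside $K$.

The idea of testing Jensen measures against hypersurfaces in general position is taken from L\o w--Wold~\cite{LoWo09} and Arosio--Wold~\cite[Section~3]{ArWo19}. There the hypersurfaces come from approximation by automorphisms of $\Cn$, and all the cubes of a grid are moved at once. The grid itself is then handled by induction on the dimension and by stability results for hulls of totally real sets. We make two changes. Our hypersurfaces come from the algebraic dependence of $n$ polynomials in $m$ variables. We also move only $n+1$ pieces at a time and let Baire's theorem combine the perturbations, so that no grid is left over. For continuous embeddings, a category result was obtained earlier by Katz~\cite{Ka86}.

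Izzo and Stout \cite[Question~4]{IzSt18} asked for the least $n$ such that every closed $m$-manifold has a smooth polynomially convex embedding into $\Cn$. For topological embeddings the answer is $m+1$, by Vodovoz--Zaidenberg~\cite{VoZa71}. For smooth ones, Gupta--Shafikov~\cite{GuSh25} obtained the bound $\lfloor 5m/4\rfloor$. Arosio--Samuelsson Kalm--Wold~\cite{ArSaWo25} obtained the value $m+1$ for $m\leq 11$ and the bound $\lfloor 5m/4\rfloor-1$ for $m\geq12$. Theorem~\ref{thm_baire} gives the answer in all dimensions.

\begin{cor}\label{cor_dim}
For every smooth compact $m$-manifold $M$, the smooth embeddings with polynomially convex image are dense in $\cont^\infty(M,\C^{m+1})$.
\end{cor}

No closed $m$-manifold in $\C^m$ is polynomially convex \cite[Corollary~2.3.5]{St07}, so $m+1$ is optimal. In their ranges of dimensions, \cite{ArSaWo25} and \cite{GuSh25} also prove that polynomials are dense in the continuous functions on the image. The corollary makes no such claim.

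\section{Background material}\label{sec_back}

We use the following notation.
\begin{itemize}
\item Polynomials on $\Cn$ are holomorphic, and measures are Borel measures.
\item $Z=(z,w_1,\dots,w_{2k-2},\zeta_1,\dots,\zeta_k)$ are coordinates on $\C^{3k-1}$, and $w=u+iv$.
\item $\xi=(z,u)\in\C\times\rl^{2k-2}$, and $b_\sigma=u_{2\sigma-1}+iu_{2\sigma}$ for $1\leq\sigma\leq k-1$.
\item $O(j)$ stands for a smooth function of $\xi$ whose derivatives of order less than $j$ vanish at $\xi=0$.
\end{itemize}

The \emph{polynomial hull} $\widehat X$ of a compact set $X\subset\Cn$ consists of the points $a$ such that $|P(a)|\leq\max_X|P|$ for all polynomials $P$, and $\widehat\emptyset=\emptyset$. The set $X$ is \emph{polynomially convex} if $\widehat X=X$. The only fact about hulls that our proofs require is the existence of \emph{Jensen measures}, a classical consequence of the Hahn--Banach theorem due to Bishop (\cite{Bi63}; see also \cite[Section~1.2]{St07}). \emph{For each $a\in\widehat X$ there is a probability measure $\mu$ on $X$ such that, for all polynomials $P$,}
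\begin{equation}\label{eq_jensen}
P(a)=\int P\,d\mu\qquad\text{and}\qquad \log|P(a)|\leq\int\log|P|\,d\mu .
\end{equation}

A submanifold $M\subset\Cn$ is \emph{totally real} at $p$ if $T_pM$ contains no complex line. Otherwise $p$ is a \emph{CR-singularity}. Suppose that $\dim M=2k$ and $n=3k-1$, $k>1$. An interior CR-singularity $p$ is \emph{nondegenerate} if, in some local holomorphic coordinates centred at $p$, the manifold is a graph over $\xi$ of the form
\begin{equation}\label{eq_form}
\begin{aligned}
v&=O(3), & \zeta_1&=\zbar(z+b_1)+O(3),\\
\zeta_\sigma&=\zbar\, b_\sigma+O(3)\quad(2\leq\sigma\leq k-1),\qquad & \zeta_k&=\zbar^2+O(3).
\end{aligned}
\end{equation}
Without the error terms, this is the Beloshapka--Coffman normal form, and \eqref{eq_form} is equivalent to the rank conditions on second derivatives imposed in \cite{Be97,Co06}. By truncating their Taylor series, we may take the new coordinate functions to be polynomials in the old ones. A nondegenerate CR-singularity is \emph{generic} if $M$ is real analytic near it.

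The following general position statement is well known, and it is also the starting point in \cite{GuSh20}. A proof is included in Section~\ref{sec_app} for completeness.

\begin{lemma}\label{lem_position}
Let $k>1$ and $s\geq2$. Every smooth embedding of a compact $2k$-manifold into $\C^{3k-1}$ is a $\cont^s$-limit of smooth embeddings whose images are totally real except at finitely many generic CR-singularities.
\end{lemma}

\section{Proof of Theorem~\ref{thm_baire} and Corollary~\ref{cor_dim}}\label{sec_global}

We begin with the only perturbation that the proof needs.

\begin{lemma}\label{lem_alg}
Let $Q_0,\dots,Q_n\subset M\setminus K$ be pairwise disjoint compact sets, each contained in a coordinate chart. Then $\E$ has a dense subset of maps $G$ with the following property: there are polynomials $P_0,\dots,P_n$ with no common zero in $\Cn$ such that $P_j\circ G=0$ on $Q_j$ for every $j$.
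\end{lemma}

\begin{proof}
Let $F\in\E$ and $r\geq 1$. Choose smooth functions $\chi_j$ with pairwise disjoint compact supports in $M\setminus K$, such that $\chi_j=1$ on $Q_j$ and $\supp\chi_j$ lies in the chart containing $Q_j$. By the Weierstrass theorem, there are maps $f_j$ that are polynomial in the $m$ coordinates of that chart and are as $\cont^r$-close to $F$ on $\supp\chi_j$ as we wish. For small $c_0,\dots,c_n\in\Cn$, the map
\[
G=F+\sum_{j=0}^n\chi_j\,(f_j+c_j-F)
\]
is $\cont^r$-close to $F$, belongs to $\E$, and equals $f_j+c_j$ on $Q_j$.

The polynomials $R$ on $\Cn$ of degree at most $d$ form a space of dimension $\binom{d+n}{n}$, while the compositions $R\circ f_j$ lie in a space of dimension at most a constant times $d^m$. Since $m<n$, there is a polynomial $R_j\neq0$ with $R_j\circ f_j=0$. Then $P_j=R_j(\,\cdot-c_j)$ vanishes on $G(Q_j)$.

Let $V_j$ be the zero set of $R_j$. The $P_j$ have a common zero exactly when $(c_0,\dots,c_n)$ lies in the image of the map
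\[
\Cn\times V_0\times\dots\times V_n\to(\Cn)^{n+1},\qquad (a,y_0,\dots,y_n)\mapsto(a-y_0,\dots,a-y_n).
\]
The domain is an algebraic set of dimension at most $n+(n+1)(n-1)=n(n+1)-1$, so the image has measure zero. We choose $(c_0,\dots,c_n)$ small and outside this image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_baire}]
The space $\E$ is open in a closed affine subspace of the Fr\'echet space $\cont^\infty(M,\Cn)$, so it is a Baire space. A \emph{Jensen pair} for $F\in\E$ will mean a point $a\in\Cn$ and a probability measure $\mu$ on $M$ such that
\begin{equation}\label{eq_pair}
\log|P(a)|\leq\int_M\log|P\circ F|\,d\mu\qquad\text{for all polynomials }P.
\end{equation}
For such a pair,
\begin{equation}\label{eq_vanish}
\text{if $P\circ F$ vanishes on a set of positive $\mu$-measure, then $P(a)=0$.}
\end{equation}

Fix a countable family $\mathcal Q$ of compact subsets of $M\setminus K$, each contained in a chart, that includes a neighbourhood basis of every point of $M\setminus K$. Given pairwise disjoint $Q_0,\dots,Q_n\in\mathcal Q$ and an integer $N\geq1$, let $\A=\A(Q_0,\dots,Q_n;N)$ be the set of $F\in\E$ that have a Jensen pair $(a,\mu)$ with $\mu(Q_j)\geq1/N$ for all $j$.

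\emph{The set $\A$ is closed.} Let $F_i\in\A$ converge to $F\in\E$, and let $(a_i,\mu_i)$ be corresponding pairs. Applying \eqref{eq_pair} to the coordinate functions shows that the $a_i$ are bounded. After passing to a subsequence, $a_i\to a$ and $\mu_i\to\mu$ weakly. Since $Q_j$ is compact, $\mu(Q_j)\geq\limsup_i\mu_i(Q_j)\geq1/N$. For every polynomial $P$ and every $\delta>0$,
\[
|P(a_i)|\leq\exp\int_M\log\big(|P\circ F_i|+\delta\big)\,d\mu_i ,
\]
and the integrands converge uniformly. Letting $i\to\infty$ and then $\delta\downarrow0$ gives \eqref{eq_pair}. Thus $F\in\A$.

\emph{The set $\A$ has empty interior.} No map $G$ as in Lemma~\ref{lem_alg} lies in $\A$, because by \eqref{eq_vanish} the point $a$ would be a common zero of $P_0,\dots,P_n$.

There are countably many sets $\A$, so the complement of their union is a dense $G_\delta$ in $\E$. Take $F$ in this complement and $a\in\widehat{F(M)}\setminus F(M)$. By \eqref{eq_jensen}, $F$ has a Jensen pair $(a,\mu)$. The measure $\mu$ has no atoms: for each $x\in M$ some affine function vanishes at $F(x)$ but not at $a$, so $\mu(\{x\})=0$ by \eqref{eq_vanish}.

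Suppose that $\mu(M\setminus K)>0$. Then $\supp\mu$ has infinitely many points outside $K$. Any $n+1$ of them have pairwise disjoint neighbourhoods $Q_0,\dots,Q_n\in\mathcal Q$, and each $Q_j$ has positive measure. Hence $F\in\A(Q_0,\dots,Q_n;N)$ for large $N$, a contradiction. So $\mu$ is carried by $K$, where $F=F_0$, and \eqref{eq_pair} gives $a\in\widehat{F_0(K)}$. This proves that $\widehat{F(M)}\subset F(M)\cup\widehat{F_0(K)}$. The opposite inclusion holds because $F_0(K)\subset F(M)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_dim}]
Embeddings are dense in $\cont^\infty(M,\rl^{2m+2})$ by Whitney's theorem. Apply Theorem~\ref{thm_baire} with $n=m+1$ and $K=\emptyset$.
\end{proof}

\section{Proof of Theorem~\ref{thm_main}}\label{sec_local}

To preserve real analyticity at the CR-singularities, we keep a neighbourhood of them fixed, and this neighbourhood has to be polynomially convex. The next lemma will ensure that it is. The use of a product of differences with positive real part goes back to Wermer's work on totally real graphs~\cite{We64}.

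\begin{lemma}\label{lem_local}
Let $p$ be a nondegenerate CR-singularity of a smooth $2k$-dimensional submanifold $M\subset\C^{3k-1}$. There are a neighbourhood $U$ of $p$ in $M$ and a polynomial $H$ on $\C^{3k-1}\times\C^{3k-1}$, vanishing on the diagonal, such that $\rea H(Z,Z')>0$ for all distinct $Z,Z'\in U$.
\end{lemma}

\begin{proof}
In the coordinates of \eqref{eq_form}, set
\begin{gather*}
g(Z)=3z\zeta_k+\sum_{\sigma=1}^{k-1}(w_{2\sigma-1}-iw_{2\sigma})\zeta_\sigma,\\
H(Z,Z')=(z-z')\big(g(Z)-g(Z')\big)+\sum_{\tau=1}^{2k-2}(w_\tau-w'_\tau)^2 .
\end{gather*}
These are polynomials in the original coordinates as well, and $H$ vanishes on the diagonal. On $M$ we regard $g$ and $v$ as functions of $\xi$. By \eqref{eq_form},
\[
g=(3|z|^2+|u|^2)\zbar+\overline{b_1}\,|z|^2+O(4),
\]
and so
\[
g_{\zbar}=6|z|^2+|u|^2+\overline{b_1}\,z+O(3),\qquad g_z=3\zbar^2+\overline{b_1}\,\zbar+O(3).
\]
Note that $|b_1|\leq|u|$ and $3|z|^2+|u|^2-2|u||z|\geq\frac12|\xi|^2$. Hence there is a constant $C$ such that, on every small enough ball $|\xi|\leq r$,
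\begin{equation}\label{eq_der}
\rea g_{\zbar}-|g_z|\geq\tfrac13|\xi|^2,\qquad |g_u|\leq C|\xi|^2,\qquad \|dv\|\leq C|\xi|^2 .
\end{equation}

Let $Z\neq Z'$ be the points of $M$ over $\xi,\xi'$ in this ball. Write $\Delta f=f(\xi)-f(\xi')$ and
\[
\rho=\int_0^1|\xi'+t(\xi-\xi')|^2\,dt\in(0,r^2].
\]
Integrating $dg$ and $dv$ along the segment from $\xi'$ to $\xi$ and using \eqref{eq_der}, we get
\begin{align*}
\rea(\Delta z\,\Delta g)&\geq\tfrac13\rho|\Delta z|^2-C\rho|\Delta z||\Delta u|,\\
\rea\sum_\tau(\Delta w_\tau)^2=|\Delta u|^2-|\Delta v|^2&\geq|\Delta u|^2-C^2\rho^2\big(|\Delta z|^2+|\Delta u|^2\big).
\end{align*}
Since $C\rho|\Delta z||\Delta u|\leq\frac12C^2\rho^2|\Delta z|^2+\frac12|\Delta u|^2$, adding the two lines gives
\[
\rea H(Z,Z')\geq\big(\tfrac13-\tfrac32C^2\rho\big)\rho\,|\Delta z|^2+\big(\tfrac12-C^2\rho^2\big)|\Delta u|^2 .
\]
This is positive if $r$ is small enough.
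\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Lemma~\ref{lem_position}, we may assume that $M$ is totally real except at generic CR-singularities $p_1,\dots,p_\ell$. Choose a linear function $\lambda:\C^{3k-1}\to\C$ with distinct values at these points. Choose compact neighbourhoods $K_j$ of $p_j$ in $M$ so small that Lemma~\ref{lem_local} holds on $K_j$, with a polynomial $H_j$, and that the sets $\lambda(K_j)$ lie in pairwise disjoint closed disks. Let $K=K_1\cup\dots\cup K_\ell$, which is empty if $\ell=0$.

We claim that $K$ is polynomially convex. Let $a\in\widehat K$, and let $\mu$ be a measure on $K$ as in \eqref{eq_jensen}. By Runge's theorem, the indicator function of $K_j$ is a uniform limit on $K$ of polynomials in $\lambda$. Since $\int P^2d\mu=(\int P\,d\mu)^2$ for all polynomials $P$, it follows that $\mu(K_j)=\mu(K_j)^2$. So $\mu$ is carried by a single $K_j$. Applying \eqref{eq_jensen} in each variable,
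\[
\iint H_j(Z,Z')\,d\mu(Z)\,d\mu(Z')=H_j(a,a)=0 .
\]
The real part of the integrand is zero on the diagonal of $K_j\times K_j$ and positive off it. Hence $\supp\mu$ is a single point, and by \eqref{eq_jensen} that point is $a$. Thus $a\in K$, as claimed.

Now apply Theorem~\ref{thm_baire} to $K$ and the inclusion map $F_0$ of $M$; this is possible because $2k<3k-1$. We obtain embeddings $F$, arbitrarily $\cont^s$-close to $F_0$ and equal to it on $K$, for which $M'=F(M)$ satisfies
\[
\widehat{M'}=M'\cup\widehat K=M'\cup K=M'.
\]
The manifold $M$ is totally real at every point of the compact set $\overline{M\setminus K}$, and this persists under $\cont^1$-small perturbations. Near each $p_j$, the manifolds $M'$ and $M$ coincide. So if $F$ is close enough to $F_0$, the only CR-singularities of $M'$ are $p_1,\dots,p_\ell$, and they are generic.
\end{proof}

\section{Appendix: Proof of Lemma~\ref{lem_position}}\label{sec_app}

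The transversality count below is standard (see Domrin~\cite{Do95}), and the quadratic normalization is that of Beloshapka~\cite{Be97} and Coffman~\cite{Co06}.

The image of an embedding $F$ is totally real at $F(x)$ if and only if the complex-linear extension of $dF_x$ to $\C\otimes T_xM$ is injective. The complex $(3k-1)\times2k$ matrices with $\nu$-dimensional kernel form a submanifold of real codimension $2\nu(k-1+\nu)$. This equals $2k$ for $\nu=1$ and exceeds $2k$ for $\nu>1$. By Thom's transversality theorem~\cite{GoGu73}, after a small perturbation the $1$-jet of $F$ meets only the stratum $\nu=1$, and does so transversally and away from $\partial M$. The CR-singularities then form a closed discrete set, so they are finite in number.

Near one of them, in suitable complex affine coordinates, the image is a graph
\[
v=\phi(\xi)=O(2),\qquad \zeta=h(\xi)=\zbar(\beta z+\gamma\zbar+Eu)+q(z,u)+O(3).
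\]
Here $\beta,\gamma\in\C^k$, $E$ is a complex $k\times(2k-2)$ matrix, and $q$ is a quadratic polynomial map in $z$ and $u$ alone. The CR-singularities of the graph are the zeros of
\[
B=h_{\zbar}-ih_u(I+i\phi_u)^{-1}\phi_{\zbar}=\beta z+2\gamma\zbar+Eu+O(2),
\]
and transversality means that $dB_0:\C\times\rl^{2k-2}\to\C^k$ is invertible.

We perturb the graph twice near $0$. First, we change $\beta$ and $\gamma$ slightly, using a cutoff function, to make them linearly independent over $\C$; this is possible as $k>1$. Second, we replace $(\phi,h)$ by its Taylor polynomial of degree $s$ on $|\xi|\leq\delta$, cutting off on $|\xi|\leq2\delta$. The $\cont^s$-norm of this change is at most a constant times $\delta$. Both changes preserve $B(0)=0$ and are $\cont^1$-small for $B$. So $dB_0$ remains invertible, no other CR-singularity appears, and the graph is now real analytic near $0$.

It remains to reach \eqref{eq_form} by holomorphic changes of coordinates. A linear change of $\zeta$ makes $\beta$ and $\gamma$ the first and last standard basis vectors. Let $e$ be the last row of $E$. Replacing $z$ by $z+\frac12\overline e\,w$ completes the square in $\zbar^2+\zbar\,eu$ and makes that row zero. Replacing $\zeta$ by $\zeta-q(z,w)$, with the new $q$, removes $q$. The invertibility of $dB_0$ now says that the first $k-1$ rows of $E$ define a real isomorphism $\rl^{2k-2}\to\C^{k-1}$. A linear change of $w$ with real coefficients turns it into $u\mapsto(b_1,\dots,b_{k-1})$. This gives the equations for $\zeta$ in \eqref{eq_form}.

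Finally, the quadratic part of $\phi_\tau$ is a real multiple of $|z|^2$ plus the real part of a quadratic polynomial in $z$ and $u$. On the graph we have $|z|^2=\rea\big(\zeta_1-z(w_1-iw_2)\big)+O(3)$. Hence $v_\tau=\rea R_\tau+O(3)$ there, where $R_\tau$ is a multiple of $\zeta_1$ plus a quadratic form in $(z,w)$. Replacing $w_\tau$ by $w_\tau-iR_\tau$ gives $v=O(3)$. This changes $u$ only by $O(2)$ on the graph, so the equations for $\zeta$ keep their form. \qed

\end{document}
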